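\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pr}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newenvironment{rem}{\begin{remark}\rm}{\end{remark}}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}

\title{Uniqueness of the Equilibrium Pricing Rule in the Continuous-Time Kyle Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document} \maketitle

\begin{abstract}
Kyle's model of insider trading, in which informed orders reach the market through a Gaussian channel with feedback, is the standard account of how private information enters prices. Its continuous-time equilibrium has been known since 1985, but it has been shown to be unique only among pricing rules of a prescribed linear or Markovian form. We prove that the equilibrium pricing rule is unique among all measurable, path-dependent rules. The result holds for several assets, any payoff with finite variance, mixed strategies, gradual arrival of information, stochastic liquidity and random deadlines. For the model of Kyle and Back we describe all equilibria. We also show that discrete-time equilibrium prices, linear or not, converge to the continuous-time ones if the payoff is bounded or the pricing rules obey a growth condition. The proof adapts an idea of Han and Song: we differentiate the insider's profit on a probability space that does not move with the deviation.
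\end{abstract}

\section{Introduction}

Consider a market in which $d$ assets are traded during the time interval $[0,1)$, and in which the cumulative order flow is
\begin{equation} \label{flow}
Y_t=\int_0^t \alpha_s\,ds+B_t .
\end{equation}
Here the standard Brownian motion $B$ represents noise traders, and $\alpha$ is the trading rate of an insider who knows the payoff vector $V$ and sees the past of $Y$. Market makers see only $Y$ and quote the price $P_t=p_t(Y)$. In equilibrium, $P_t$ is the minimum mean-square error estimate of $V$, and $\alpha$ maximizes the profit $\E\int_0^1(V-P_t)\cdot\alpha_t\,dt$ against the rule $p$. Kyle~\cite{kyle} found an equilibrium for Gaussian $V$. Back~\cite{back} treated non-Gaussian payoffs, and Back, Cocquemas, Ekren and Lioui~\cite{bcel} treated several assets. In all these cases the rule is
\begin{equation} \label{back-rule}
p_t(Y)=H(t,Y_t),\qquad H(t,y)=\E\big[\nabla\Gamma(y+\sqrt{1-t}\,\xi)\big],
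\end{equation}
where $\xi$ is standard normal and $\nabla\Gamma$ is the optimal transport map from $\xi$ to $V$.

This model underlies much of the theory of market liquidity. It has been extended to gradually arriving information~\cite{bp}, random deadlines~\cite{bb}, stochastic liquidity~\cite{cdf}, and many other settings. Its predictions are properties of the equilibrium that was constructed, so it matters whether there are others.

That question has been answered only within restricted classes. Kyle proved uniqueness among linear equilibria, and Back among rules that depend on the order flow only through its current value. Cho~\cite{cho} and \c{C}etin and Danilova~\cite{cd} analyzed rules driven by a weighted integral of the flow. Qiao and Zhang~\cite{qz} proved uniqueness without such restrictions, for a variant of the model and a short horizon. More is known for a single auction. McLennan, Monteiro and Tourky~\cite{mmt} proved uniqueness there under an analyticity hypothesis, which we understand has since been removed~\cite{mt}. Rochet and Vila~\cite{rv} gave a variational proof for an insider who sees the current noise. To our knowledge, the continuous-time problem with an arbitrary pricing rule has remained open.

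Our approach comes from the work of Han and Song~\cite{hs} on the I-MMSE relationship for feedback channels of the form (\ref{flow}). Their observation is that an expectation is much easier to differentiate if it is first written on a probability space that does not depend on the parameter. They apply it to mutual information and the signal-to-noise ratio. We apply it to the insider's profit and the size of a deviation.

The usual treatment of (\ref{flow}) works on the space of order flows, whose law changes with the strategy. It leads to a Hamilton--Jacobi--Bellman equation, and it needs a rule that is a smooth function of finitely many state variables.

We fix instead the joint law of $V$ and a Brownian motion $I$ that the insider is able to produce as the order flow. The innovation process of any equilibrium is such an $I$. Now let the insider produce the flow $Y^\theta=I+\theta\int_0^{\cdot}h_s\,ds$, where $h$ is adapted to $I$. Up to localization, his profit against an \emph{arbitrary} rule $p$ is
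\begin{equation} \label{idea}
\E[V\cdot I_1]+\theta\,\E\int_0^1\big(V-p_t(Y^\theta)\big)\cdot h_t\,dt .
\end{equation}
The unknown rule appears only in a term that already carries the factor $\theta$. Hence (\ref{idea}) can be differentiated at $\theta=0$ even when $p$ is merely measurable. We will see that $\E[V\cdot I_1]$ is the profit in \emph{every} equilibrium. The derivative must therefore vanish against every equilibrium rule, and this determines the rule.

Section~\ref{model} defines the model and recalls why (\ref{back-rule}) is an equilibrium. Section~\ref{discrete} shows that it is the limit of discrete-time equilibria. Section~\ref{continuous} contains our main results, Theorems~\ref{main-1} and~\ref{main-2}. Section~\ref{outlook} lists what remains open, and routine technical facts are proved in the Appendices.

\section{The Model and an Existing Result} \label{model}

\subsection{The continuous-time model}

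Fix a horizon $T\in(0,\infty]$. Continuous-time filtrations are completed and made right-continuous. The data are as follows.
\begin{itemize}
\item A filtration $\{\cE_t\}$ carries the insider's exogenous information, including any random numbers he uses. The payoff $V\in\R^d$ is $\cE_\infty$-measurable.
\item A c\`adl\`ag $\{\cE_t\}$-adapted process $S$, with natural filtration $\{\cS_t\}$, is public. The volatility $\sigma_t$ of noise trading is a progressively measurable $d\times d$ matrix functional of $S$.
\item A standard Brownian motion $B$ in $\R^d$ is independent of $\cE_\infty$. The insider's filtration $\{\cG_t\}$ is generated by $\{\cE_t\}$ and $B$.
\end{itemize}
We assume throughout that
\begin{itemize}
\item[(a)] $\E|V|^2<\infty$ and $\E\int_0^T|\sigma_t|^2dt<\infty$;
\item[(b)] $\E[\zeta|\cE_t]=\E[\zeta|\cS_t]$ for every bounded function $\zeta$ of the path $S$.
\end{itemize}
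Condition (b) says that the insider has no advance knowledge of the public process. By independence, every $\{\cE_t\}$-martingale is a $\{\cG_t\}$-martingale whose covariation with $B$ is zero. This applies to the insider's valuation $V_t=\E[V|\cG_t]=\E[V|\cE_t]$.

A \emph{strategy} is a $\{\cG_t\}$-progressive process $\alpha$ with $\int_0^t|\alpha_s|^2ds<\infty$ a.s.\ for all $t<T$. The insider orders $\sigma_t\alpha_t\,dt$, and the noise traders order $\sigma_t\,dB_t$. The (normalized) \emph{flow} of $\alpha$ is the process $Y$ in (\ref{flow}). We write $\{\cF^Y_t\}$ for the filtration generated by $S$ and $Y$.

A \emph{pricing rule} is any progressively measurable functional $p_t(S,y)\in\R^d$ such that
\begin{equation} \label{rule}
\int_0^t|\sigma_s^{\top}p_s(S,B)|^2\,ds<\infty\quad\mbox{a.s.\ for all } t<T .
\end{equation}
Thus we only ask that prices do not explode when the insider abstains. By Lemma~\ref{laws}(i), (\ref{rule}) then holds along the flow of every strategy. The insider's cumulative gain and his profit are
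\[
G_t=\int_0^t\big(V_s-p_s(S,Y)\big)\cdot\sigma_s\alpha_s\,ds,\qquad
\Pi(\alpha,p)=\E\Big[\liminf_{t\uparrow T}G_t\Big].
\]
To exclude doubling strategies, we call $\alpha$ \emph{admissible} against $p$ if $\E[\sup_{t<T}G_t^-]<\infty$.

\begin{definition}
A pair $(p,\alpha)$ is an equilibrium if $\alpha$ maximizes $\Pi(\cdot,p)$ among the strategies admissible against $p$, and $p_t(S,Y)=\E[V|\cF^Y_t]$ a.s.\ for almost every $t$. We write $P_t$ for the c\`adl\`ag version of $\E[V|\cF_t^Y]$.
\end{definition}

\subsection{The equilibrium of Kyle and Back} \label{kb}

By the \emph{Kyle--Back model} we mean the case where $T=1$, $S$ is constant, $\sigma$ is the identity, and $\cE_t$ is generated by $V$ and an independent uniform variable $U$. A constant invertible $\sigma$ reduces to this case on replacing $V$ by $\sigma^\top V$.

Let $\xi$ be standard normal in $\R^d$. Brenier's theorem~\cite{brenier} provides a convex function $\Gamma:\R^d\to\R$ such that $\nabla\Gamma(\xi)$ has the law of $V$, and such that
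\begin{equation} \label{brenier}
w^*=\max\big\{\E[V'\cdot\xi]:\ V' \mbox{ has the law of } V\big\}
\end{equation}
is attained only by $V'=\nabla\Gamma(\xi)$. Using $U$, we take $\xi$ to be $\cE_0$-measurable with $V=\nabla\Gamma(\xi)$. By the Gaussian Poincar\'e inequality, $\Gamma(\xi)$ is square integrable. So $\Gamma(t,y)=\E[\Gamma(y+\sqrt{1-t}\,\xi)]$ is a smooth solution of the backward heat equation for $t<1$, and its gradient is the function $H$ in (\ref{back-rule}).

The next result is essentially that of~\cite{back,bcel}. We prove it because our class of admissible strategies is different.

\begin{pr} \label{existence}
In the Kyle--Back model, let $\alpha$ be a strategy whose flow $Y$ is a Brownian motion in its own filtration and satisfies $V=\nabla\Gamma(Y_1)$. Then $(H,\alpha)$ is an equilibrium with profit $w^*$. One such strategy is $\alpha_t=(\xi-Y_t)/(1-t)$.
\end{pr}

\begin{proof}
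Let $\Gamma^*$ be the Legendre transform of $\Gamma$. For an arbitrary strategy, put
\[
J_t=\Gamma(t,Y_t)-V\cdot Y_t+\Gamma^*(V).
\]
Then $J_t\ge0$ by the Jensen and Fenchel--Young inequalities, and $\E[J_0]=w^*$. Against the rule $H$, It\^o's formula gives
\[
G_t=J_0-J_t+M_t,\qquad M_t=\int_0^t\big(H(s,Y_s)-V\big)\cdot dB_s .
\]
If the strategy is admissible, the local martingale $M$ is bounded below by the integrable variable $-J_0-\sup_tG_t^-$. It is then a supermartingale, and Fatou's lemma shows that the profit is at most $w^*$.

For $\alpha$ as in the statement, $H(t,Y_t)=\E[V|\cF_t^Y]$, so $M$ is bounded in $L^2$. By Doob's inequality $\sup_tJ_t$ is integrable, and $J_t\to0$ as $t\uparrow1$. Hence $\alpha$ is admissible and earns $w^*$. Finally, the flow of the last strategy is $Y_t=t\xi+(1-t)\int_0^t(1-s)^{-1}dB_s$. This is a centered Gaussian process with Brownian covariance and $Y_1=\xi$.
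\end{proof}

\section{Equilibria in Discrete Time} \label{discrete}

Keep the notation of Section~\ref{kb}, and let trading take place in $N\ge2$ auctions:
\[
Y_n=X_n(V,U,Y_1^{n-1})+Z_n,\qquad n=1,\ldots,N .
\]
Here $Y_1^n=(Y_1,\ldots,Y_n)$, the orders $X_n$ are square integrable, and the $Z_n$ are independent of each other and of $(V,U)$. Their coordinates are independent normals with mean $0$ and variance $\Delta=1/N$. The prices are $P_n=p_n(Y_1^n)$, and the profit is $\Pi=\sum_n\E[(V-P_n)\cdot X_n]$. We call $(p,X)$ an \emph{$\eps$-equilibrium} if $P_n=\E[V|Y_1^n]$ for all $n$, and no strategy with integrable gains earns more than $\Pi+\eps$ against $p$.

Let $\omega(\delta)$ be the supremum of $\E|V'-\nabla\Gamma(\xi)|^2$ over the couplings in (\ref{brenier}) with $\E[V'\cdot\xi]\ge w^*-\delta$. By Lemma~\ref{stability}, $\omega(\delta)\to0$ as $\delta\to0$, and $\omega(\delta)\le2L\delta$ if $\nabla\Gamma$ is $L$-Lipschitz.

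\begin{thm} \label{main-discrete}
Let $(p,X)$ be an $\eps$-equilibrium, and put
\[
K=\max_n\big(\E|p_n(Z_1^n)|^2\big)^{1/2},\qquad
\delta=\eps+\frac{w^*}{N}+2^{1+d/4}\sqrt d\;\frac{K\log N}{\sqrt N}.
\]
Then $w^*-\delta\le\Pi\le w^*$. Moreover, on an enlarged probability space there is a standard Brownian motion $I$ such that
\begin{equation} \label{price-convergence}
\E\Big[\max_{n\le N}\big|P_n-H(n/N,I_{n/N})\big|^2\Big]\le4\,\omega(\delta).
\end{equation}
\end{thm}

\begin{proof}
We may assume $K<\infty$.

\noindent{\bf Step 1.} We first represent the profit by a Brownian motion. Since $\E[(V-P_n)\cdot Y_n]=0$ and $\E[V\cdot Z_n]=0$, we have
\[
\E[(V-P_n)\cdot X_n]=\E[P_n\cdot Z_n].
\]
Given $(V,U,Y_1^N)$, draw $Z'_1,\ldots,Z'_N$ independently, with $Z'_n$ following the conditional law of $Z_n$ given $Y_1^n$. Let $\cK_n$ be generated by $Y_i,Z'_i$ for $i\le n$. Given $Y_1^n$, the variables $Z'_1,\ldots,Z'_n$ are independent of $(V,Y_1^N)$. Hence $\E[V|\cK_n]=P_n$. For the same reason, the law of $Z'_n$ given $\cK_{n-1}$ is that of $Z_n$ given $Y_1^{n-1}$, which is the law of $Z_n$.

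Put $I_{n/N}=Z_1'+\cdots+Z_n'$, and interpolate by independent Brownian bridges. Then $I$ is a Brownian motion, and
\[
\E[V\cdot Z_n']=\E\big[V\cdot\E[Z_n|Y_1^n]\big]=\E[P_n\cdot Z_n].
\]
Therefore $\Pi=\E[V\cdot I_1]\le w^*$.

\noindent{\bf Step 2.} For the lower bound, let the insider transmit $\xi$ by the linear feedback scheme of Elias and of Schalkwijk and Kailath~\cite{elias,sk}. Marking this deviation by tildes, set $\tilde X_N=0$ and
\[
\tilde X_n=\gamma_n\big(\xi-\E[\xi|\tilde Y_1^{n-1}]\big),\qquad\gamma_n=\Delta/s_{n-1},\qquad n<N,
\]
where $s_n$ is the variance of each coordinate of $\xi$ given $\tilde Y_1^n$. The vectors $\xi,\tilde X_n,\tilde Y_n$ are jointly Gaussian. The vector $\tilde X_n$ is independent of $\tilde Y_1^{n-1}$, and its coordinates have variance $\gamma_n\Delta$. Thus $s_0=1$ and $s_n=s_{n-1}/(1+\gamma_n)\ge s_{n-1}-\Delta$, which gives $\gamma_n\le1/(N-n+1)\le1/2$. The $\tilde Y_n$ are independent, and
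\[
\E[\tilde X_n|\xi]=\Delta\,\xi,\qquad
\E[\tilde X_n|\tilde Y_1^n]=\frac{\gamma_n}{1+\gamma_n}\tilde Y_n .
\]
The first identity gives $\E[V\cdot\tilde X_n]=\Delta w^*$.

To use the second, let $L_n$ be the density of the law of $\tilde Y_1^n$ with respect to that of $Z_1^n$. A Gaussian integral and $\prod_{j\ge2}(1-j^{-2})=1/2$ give
\[
\E\big[|Z_n|^2L_n^2(Z_1^n)\big]=d\Delta\,\frac{1+\gamma_n}{1-\gamma_n}\prod_{i\le n}(1-\gamma_i^2)^{-d/2}
\le2^{d/2}d\Delta\,\frac{1+\gamma_n}{1-\gamma_n}.
\]
By the Cauchy--Schwarz inequality the gains are integrable, and
\[
\E[\tilde X_n\cdot p_n(\tilde Y_1^n)]
=\frac{\gamma_n}{1+\gamma_n}\E\big[Z_n\cdot p_n(Z_1^n)L_n(Z_1^n)\big]
\le\frac{2^{d/4}\sqrt{d\Delta}\,K\gamma_n}{\sqrt{1-\gamma_n^2}} .
\]
Since $\sum_{n<N}\gamma_n\le\log N$, the deviation earns at least $w^*-\delta+\eps$. Hence $\Pi\ge w^*-\delta$.

\noindent{\bf Step 3.} By the first two steps, $\E|V-\nabla\Gamma(I_1)|^2\le\omega(\delta)$. Since
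\[
P_n-H(n/N,I_{n/N})=\E[V-\nabla\Gamma(I_1)|\cK_n],
\]
Doob's inequality gives (\ref{price-convergence}).
\end{proof}

\begin{rem}
The density of $Y_1^n$ is everywhere positive. So if $|V|\le C$, then $|p_n|\le C$ almost everywhere, and $K\le C$. For a bounded payoff, the prices in \emph{any} sequence of $\eps_N$-equilibria with $\eps_N\to0$ therefore converge in law to the Kyle--Back price process. For an unbounded payoff we need the condition $K=o(\sqrt N/\log N)$. Kyle's linear equilibria satisfy it with $K^2\le\E|V|^2$, because their flows are orthogonal with variances at least $\Delta$.
\end{rem}

\begin{rem}
The same limiting martingale arises in De Meyer's zero-sum trading games~\cite{demeyer}, and Step 1 is close in spirit to his bound on the variation of a martingale. Kyle's game is not zero-sum, since prices are set by Bayes' rule rather than by an opponent. Step 2 supplies the guarantee that the insider would have in a zero-sum game.
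\end{rem}

\section{Equilibria in Continuous Time} \label{continuous}

We begin with the general model of Section~\ref{model}. By Lemma~\ref{laws}(ii), the flow of any strategy can be written as
\begin{equation} \label{innovation}
Y_t=\int_0^tb_s\,ds+I_t,
\end{equation}
where $b$ is an $\{\cF_t^Y\}$-progressive strategy and the \emph{innovation} $I$ is an $\{\cF_t^Y\}$-Brownian motion.

\begin{thm} \label{main-1}
Assume Conditions (a) and (b). Let $(p,\alpha)$ and $(p',\alpha')$ be two equilibria, and let $P$ and $I$ be the price and the innovation of the first. Then
\begin{equation} \label{same-profit}
\Pi(\alpha',p')=\Pi(\alpha,p)=\E\Big[V\cdot\int_0^T\sigma_t\,dI_t\Big].
\end{equation}
The pair $(S,I)$ has the law of $(S,B)$, and, a.s.\ for almost every $t$,
\begin{equation} \label{same-rule}
\sigma_t^\top p'_t(S,I)=\sigma_t^\top p_t(S,I)=\sigma_t^\top P_t .
\end{equation}
In particular, if $\sigma$ is invertible, then all equilibria have the same pricing rule up to null sets, and the same joint law of $S$ and the price process.
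\end{thm}

For the Kyle--Back model we can describe the equilibria completely.

\begin{thm} \label{main-2}
In the Kyle--Back model, let the covariance matrix of $V$ be nonsingular. A pricing rule $p$ and a strategy $\alpha$ with flow $Y$ form an equilibrium if and only if
\begin{itemize}
\item[(i)] $p_t(y)=H(t,y_t)$ for almost every $t$ and Wiener-almost every $y$;
\item[(ii)] $Y$ is a Brownian motion in its own filtration;
\item[(iii)] $V=\nabla\Gamma(Y_1)$ a.s.
\end{itemize}
\end{thm}

\begin{rem}
If $V$ is normal with mean $\mu$ and covariance $\Sigma$, then $H(t,y)=\mu+\Sigma^{1/2}y$. So every equilibrium has Kyle's linear price and constant market depth. The strategy itself cannot be pinned down further, since all strategies satisfying (ii) and (iii) are optimal.
\end{rem}

\begin{rem}
Theorem~\ref{main-1} covers gradually arriving information as in~\cite{bp} through the choice of $\{\cE_t\}$, and stochastic liquidity as in~\cite{cdf} by taking $S=\sigma$. An independent random deadline $\tau$ with finite mean, as in~\cite{bb}, corresponds to $T=\infty$ and $S_t=\sigma_t=\one_{\{t<\tau\}}$. Then (\ref{same-rule}) determines the rule until the deadline. For these models the theorem asserts uniqueness only. It needs no formula for an equilibrium.
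\end{rem}

\subsection{Covert strategies}

Call a strategy $a$ \emph{covert} if its flow $I=B+\int_0^{\cdot}a_s\,ds$ is a Brownian motion in some filtration $\{\cF_t\}$ with $\cS_t\subset\cF_t\subset\cG_t$. This is a version of the inconspicuous trading of~\cite{back,cho}. For such a strategy we put
\[
R_t=\int_0^t\sigma_s\,dI_s,\qquad w(a)=\E[V\cdot R_T].
\]
By Condition (a), $R$ is an $\{\cF_t\}$-martingale bounded in $L^2$. The following lemma says that the expected gain of a covert strategy does not depend on the prices it faces.

\begin{lem} \label{covert}
Let $a$ be covert, and let $\pi$ be $\{\cF_t\}$-progressive. Let $\tau$ be an $\{\cF_t\}$-stopping time, bounded by a constant less than $T$, such that $\int_0^\tau|\sigma_s^\top\pi_s|^2ds$ is bounded. Then
\[
g_t=\int_0^{t\wedge\tau}(V_s-\pi_s)\cdot\sigma_sa_s\,ds
\]
satisfies $\E[\sup_t|g_t|]<\infty$ and $\E[g_\tau]=\E[V\cdot R_\tau]$.
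\end{lem}

\begin{proof}
The process $R$ is also a $\{\cG_t\}$-semimartingale, with $dR_s=\sigma_sa_s\,ds+\sigma_s\,dB_s$. Its covariation with $V_t$ is zero, and $\int\pi\cdot dR$ is the same in both filtrations. Integrating by parts, we get for $t\le\tau$
\[
g_t=V_t\cdot R_t-\int_0^tR_s\cdot dV_s-\int_0^t\pi_s\cdot dR_s-\int_0^t(V_{s-}-\pi_s)\cdot\sigma_s\,dB_s .
\]
The second integral is an $\{\cF_t\}$-local martingale, and the other two are $\{\cG_t\}$-local martingales. The variables
\[
\sup_t|V_t|,\qquad\sup_t|R_t|,\qquad[V]_T^{1/2},\qquad\Big(\int_0^T|\sigma_t|^2dt\Big)^{1/2}
\]
are square integrable. By the Burkholder--Davis--Gundy and Cauchy--Schwarz inequalities, all four terms have integrable suprema on $[0,\tau]$. So the three integrals have mean zero at time $\tau$. Finally, $\E[V_\tau\cdot R_\tau]=\E[V\cdot R_\tau]$.
\end{proof}

\subsection{The derivative of the profit}

The next proposition is the rigorous form of (\ref{idea}). It holds for every pricing rule, whether or not the rule belongs to an equilibrium.

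\begin{pr} \label{derivative}
Let $p$ be a pricing rule, and let $\Pi^*(p)$ be the supremum of the profits of the strategies admissible against it. Let $a$ be covert, with flow $I$ and filtration $\{\cF_t\}$. Then $\Pi^*(p)\ge w(a)$. If equality holds, then
\[
\sigma_t^\top p_t(S,I)=\sigma_t^\top\E[V|\cF_t]\quad\mbox{a.s.\ for almost every } t .
\]
\end{pr}

\begin{proof}
Fix constants $T_j<T$ increasing to $T$.

\noindent{\bf Step 1.} We define a family of flows on the probability space of $(V,S,I)$. Fix $0\le r<r'<T$, an event $A\in\cF_r$, a unit vector $e$ and a level $m>0$. For a path $y$, let
\[
\rho(y)=\inf\Big\{t:\int_0^t|\sigma_s^\top p_s(S,y)|^2ds\ge m\Big\}.
\]
Put $k_t=(t\wedge r'-r)^+e$. For $\theta\in\R$, define
\[
\rho_\theta=r'\wedge\rho(I+\theta k),\qquad
h^\theta_t=e\,\one_A\one_{\{r<t\le\rho_\theta\}},\qquad
Y_t^\theta=I_t+\theta\int_0^th_s^\theta\,ds .
\]
Then $\rho_\theta$ is an $\{\cF_t\}$-stopping time, and $Y^\theta$ is $\{\cF_t\}$-adapted. On $A$, the paths $Y^\theta$ and $I+\theta k$ agree until time $\rho_\theta$.

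\noindent{\bf Step 2.} We compute the profit. The process $Y^\theta$ is the flow of the strategy $a+\theta h^\theta$. By (\ref{rule}) and Lemma~\ref{laws}(i), the stopping times
\[
\tau_j=T_j\wedge\inf\Big\{t:\int_0^t|\sigma_s^\top p_s(S,Y^\theta)|^2ds\ge j\Big\}
\]
increase to $T$. Let the insider use $a+\theta h^\theta$ until $\tau_j$ and then stop. Until that time he faces the prices $\pi_t=p_t(S,Y^\theta)$, which are $\{\cF_t\}$-progressive. Lemma~\ref{covert} applies to the gain from $a$. The gain from $h^\theta$ is bounded at all times by the integrable variable
\begin{equation} \label{dominate}
\sup_t|V_t|\int_0^{r'}|\sigma_t|\,dt+\sqrt{mr'} .
\end{equation}
So the strategy is admissible, and it earns
\[
\E[V\cdot R_{\tau_j}]+\theta\,\E\int_0^{\tau_j}(V_t-\pi_t)\cdot\sigma_th^\theta_t\,dt .
\]
Letting $j\to\infty$, we obtain
\begin{equation} \label{expansion}
\Pi^*(p)\ge w(a)+\theta D(\theta),
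\end{equation}
where
\[
D(\theta)=\E\Big[\one_A\int_r^{r\vee\rho_\theta}\big(V_t-p_t(S,I+\theta k)\big)\cdot\sigma_te\,dt\Big].
\]
The choice $\theta=0$ proves the first assertion.

\noindent{\bf Step 3.} We differentiate at $\theta=0$. Both $\rho_\theta$ and
\[
\int_r^{r\vee\rho_\theta}p_t(S,I+\theta k)\cdot\sigma_te\,dt
\]
have the form $\Psi(S,I+\theta k)$, with $\Psi$ bounded, measurable and independent of $\theta$. By Lemmas~\ref{laws}(iii) and~\ref{shift}, they converge in probability to their values at $\theta=0$. With the bound (\ref{dominate}), this gives $D(\theta)\to D(0)$. So the right-hand side of (\ref{expansion}) is differentiable at $\theta=0$, with derivative
\[
D(0)=\E\int_r^{r'}\one_A\,e\cdot u_t\,dt,\qquad
u_t=\one_{\{t\le\rho(I)\}}\,\sigma_t^\top\big(\E[V|\cF_t]-p_t(S,I)\big).
\]

\noindent{\bf Step 4.} Suppose that $\Pi^*(p)=w(a)$. Then the right-hand side of (\ref{expansion}) is maximal at $\theta=0$, so $D(0)=0$ for all $r,r',A$ and $e$. The process $u$ is $\{\cF_t\}$-progressive, so it agrees almost everywhere with a predictable process. Its integral over every predictable rectangle $(r,r']\times A$ vanishes, and hence $u=0$ almost everywhere. As $m\to\infty$, the time $\rho(I)$ eventually exceeds each $t<T$. This proves the second assertion.
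\end{proof}

\subsection{Proof of Theorem~\ref{main-1}}

\noindent{\bf Step 1.} Let $b$ be as in (\ref{innovation}), and put $a=\alpha-b$. The flow of $a$ is the innovation $I$, so $a$ is covert with $\cF_t=\cF_t^Y$. By Lemma~\ref{laws}(iii), $(S,I)$ has the law of $(S,B)$. We claim that
\begin{equation} \label{upper}
\Pi(\alpha,p)\le w(a).
\end{equation}
Let $\tau_j$ be the minimum of $T_j$ and the first time at which $\int_0^t(|b_s|^2+|\sigma_s^\top P_s|^2)\,ds$ reaches $j$. Then $\tau_j\uparrow T$, and
\[
G_{\tau_j}=\int_0^{\tau_j}(V_s-P_s)\cdot\sigma_sa_s\,ds+\int_0^{\tau_j}(V_s-P_s)\cdot\sigma_sb_s\,ds .
\]
By Lemma~\ref{covert}, the first term has mean $\E[V\cdot R_{\tau_j}]$. The second is absolutely integrable by the Cauchy--Schwarz inequality. It has mean zero, because $\sigma_sb_s\one_{\{s\le\tau_j\}}$ is $\cF_s^Y$-measurable and $\E[V_s-P_s|\cF_s^Y]=0$. Since $\alpha$ is admissible, Fatou's lemma gives (\ref{upper}).

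\noindent{\bf Step 2.} Define $a'$ from $(p',\alpha')$ in the same way. We use each covert strategy against the rule of the other equilibrium. By (\ref{upper}), Proposition~\ref{derivative} and the optimality of $\alpha$ and $\alpha'$,
\[
\Pi(\alpha,p)\le w(a)\le\Pi^*(p')=\Pi(\alpha',p')\le w(a')\le\Pi^*(p)=\Pi(\alpha,p).
\]
All these numbers are therefore equal, which proves (\ref{same-profit}).

\noindent{\bf Step 3.} In particular, $\Pi^*(p)=\Pi^*(p')=w(a)$. The second assertion of Proposition~\ref{derivative}, applied with $a$ to both $p$ and $p'$, gives (\ref{same-rule}).

If $\sigma$ is invertible, then $p$ and $p'$ agree almost everywhere under the law of $(S,B)$. By Lemma~\ref{laws}(i), they agree along the flow of every strategy. In each equilibrium, the price is the c\`adl\`ag version of this common rule evaluated at a pair with the law of $(S,B)$. So its joint law with $S$ is the same in both. \qed

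\subsection{Proof of Theorem~\ref{main-2}}

By Lemma~\ref{laws}(i), changing a rule on a null set changes no gains. So (i)--(iii) are sufficient by Proposition~\ref{existence}.

Conversely, let $(p,\alpha)$ be an equilibrium. Comparing it with the equilibrium of Proposition~\ref{existence}, we get from Theorem~\ref{main-1} that (i) holds, that $P_t=H(t,I_t)$, and that $\E[V\cdot I_1]=w^*$. On the other hand, (i) and Lemma~\ref{laws}(i) give $P_t=p_t(Y)=H(t,Y_t)$. Thus
\[
H(t,Y_t)=H(t,I_t)\quad\mbox{a.s.\ for almost every } t .
\]
By Lemma~\ref{injective}, $H(t,\cdot)$ is injective for $t<1$. By continuity of the paths, $Y=I$, which is (ii). Finally $\E[V\cdot Y_1]=w^*$, and (iii) follows because the maximizer in (\ref{brenier}) is unique. \qed

\section{Possible Future Directions} \label{outlook}

{\bf A fixed number of auctions.} We have not proved that Kyle's linear equilibrium is the only one for a fixed $N\ge2$. In discrete time, a private order adds to the variance of the flow, so informed trading cannot be exactly covert. This is the source of the last term of $\delta$ in Theorem~\ref{main-discrete}.

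{\bf Unbounded payoffs and existence.} We do not know whether the growth condition on $K$ holds automatically for Gaussian $V$. Nor have we addressed the existence of discrete-time equilibria for non-Gaussian payoffs. For existence in a discrete version of the game, see~\cite{kl}.

{\bf Other insiders.} Lemma~\ref{covert} uses the fact that a single risk-neutral trader controls the flow and collects all the gains from it. Risk aversion or competition among insiders would call for a different first term in (\ref{idea}).

\section*{Appendices} \appendix

\section{Key Lemmas}

\begin{lem} \label{laws}
Let $Y$ be the flow of a strategy $\alpha$.
\begin{itemize}
\item[(i)] For $t<T$, the law of $(S,(Y_s)_{s\le t})$ is absolutely continuous with respect to that of $(S,(B_s)_{s\le t})$.
\item[(ii)] The decomposition (\ref{innovation}) exists.
\item[(iii)] If $I$ is the flow of a covert strategy, then $(S,I)$ has the law of $(S,B)$.
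\end{itemize}
\end{lem}

\begin{proof}
(i) The process $B$ is a Brownian motion in the filtration $\{\cG_t\vee\cE_\infty\}$. Stop $\alpha$ when $\int|\alpha_s|^2ds$ reaches $j$, and let $Y^j$ be the resulting flow. Girsanov's theorem gives an equivalent measure that leaves the law of $S$ unchanged and makes $Y^j$ a Brownian motion independent of $S$. So every null set for $(S,B)$ is a null set for $(S,Y^j)$. With probability tending to one, $Y^j=Y$ on $[0,t]$.

(ii) Work on the space of paths $(S,y)$. Under the law of $(S,B)$, the coordinate $y$ is a Brownian motion. By (i), the law of $(S,Y)$ is locally absolutely continuous with respect to this law; let $L$ be the density process. The Kunita--Watanabe inequality gives $d\langle y,L\rangle_t=\ell_t\,dt$ with $\ell$ locally square integrable. Under the law of $(S,Y)$, the process $L$ is a.s.\ bounded away from zero on compact intervals. By Girsanov's theorem for such changes of measure~\cite[Theorem III.3.11]{js}, $y_t-\int_0^t(\ell_s/L_{s-})\,ds$ is a local martingale under that law. It is a Brownian motion by L\'evy's theorem. Take $b_t=\ell_t/L_{t-}$.

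(iii) Let $\zeta$ be a bounded function of $S$. By Condition (b), $M_t=\E[\zeta|\cG_t]$ is $\{\cS_t\}$-adapted, and hence an $\{\cF_t\}$-martingale. Also $[M,I]=[M,B]=0$. So for a deterministic square integrable $f$ with compact support in $[0,T)$,
\[
M_t\exp\Big(i\int_0^tf_s\cdot dI_s+\frac12\int_0^t|f_s|^2ds\Big)
\]
is a bounded martingale. Therefore $\E[\zeta e^{i\int f\cdot dI}]=\E[\zeta]\,e^{-\frac12\int|f|^2}$, and $I$ is independent of $S$.
\end{proof}

\begin{lem} \label{shift}
Let $\Psi$ be bounded and measurable, and let $k$ be a deterministic absolutely continuous path with $k_0=0$ and $c=\int|\dot k_t|^2dt<\infty$. Then $\Psi(S,B+\theta k)\to\Psi(S,B)$ in $L^1$ as $\theta\to0$.
\end{lem}

\begin{proof}
This is clear for bounded functions that are continuous in the second argument, and such functions are dense in $L^2$. For the approximation error $\Phi$, the Cameron--Martin formula and the Cauchy--Schwarz inequality give
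\[
\E|\Phi(S,B+\theta k)|\le e^{c\theta^2/2}\big(\E[\Phi^2(S,B)]\big)^{1/2}. \qedhere
\]
\end{proof}

\section{Two Properties of the Transport Map}

\begin{lem} \label{stability}
We have $\omega(\delta)\to0$ as $\delta\to0$. If $\nabla\Gamma$ is $L$-Lipschitz, then $\omega(\delta)\le2L\delta$.
\end{lem}

\begin{proof}
Take couplings $(V_j,\xi_j)$ with $\E[V_j\cdot\xi_j]\to w^*$. The marginals are fixed and square integrable, so every weak limit point is optimal in (\ref{brenier}). Hence the couplings converge weakly to that of $(\nabla\Gamma(\xi),\xi)$. Approximating $\nabla\Gamma$ in Gaussian $L^2$ by bounded continuous maps, we get $\E[V_j\cdot\nabla\Gamma(\xi_j)]\to\E|V|^2$. So $\E|V_j-\nabla\Gamma(\xi_j)|^2\to0$.

In the Lipschitz case, take expectations in the standard inequality
\[
|v-\nabla\Gamma(x)|^2\le2L\big(\Gamma(x)+\Gamma^*(v)-v\cdot x\big). \qedhere
\]
\end{proof}

\begin{lem} \label{injective}
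If the covariance matrix of $V$ is nonsingular, then $H(t,\cdot)$ is injective for every $t<1$.
\end{lem}

\begin{proof}
Suppose that $H(t,y)=H(t,y')$ with $e=y'-y\ne0$. Then the convex function $\Gamma(t,\cdot)$ is affine on the segment $[y,y']$. So the continuous nonnegative function
\[
z\mapsto\Gamma(y+z)+\Gamma(y'+z)-2\Gamma\Big(\frac{y+y'}{2}+z\Big)
\]
has mean zero under a nondegenerate Gaussian law, and it vanishes identically. Hence $\Gamma$ is affine on every line parallel to $e$. For any subgradient $g$ of $\Gamma$, the subgradient inequality forces the slope on each of these lines to be $g\cdot e$. Thus $e\cdot V$ is constant, a contradiction.
\end{proof}

\end{document}
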